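\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{On the Harnack inequality for parabolic equations with a nonlinear
time derivative in the optimal range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the intrinsic Harnack inequality holds for non-negative, locally bounded
weak solutions of the doubly nonlinear equation
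$$
|u_t|^{q-2}u_t-{\rm div}\big(|\nabla u|^{p-2}\nabla u\big)=0,\qquad p,q>1,
$$
in $n\ge2$ space dimensions if and only if
$$
(n-p)\,q<(n-1)\,p .
$$
In the singular part $q>p$ of this range we also prove the backward and the elliptic
Harnack inequalities. All three inequalities remain true, in the same range, for equations
with measurable coefficients.
\end{abstract}

\section{Introduction and main results}\label{S1}

This paper deals with the Harnack inequality for parabolic equations that are nonlinear in
the time derivative. Let $\Omega\subset\R^n$ be a domain, $n\ge2$, let
$\Omega_T:=\Omega\times(0,T)$, and let $p,q>1$. We consider the equation
\begin{equation}\label{eq}
a(x,t)\,|u_t|^{q-2}u_t-{\rm div}\,\mathbf A(x,\nabla u)=0,\qquad (x,t)\in\Omega_T .
\end{equation}
Here $a$ is measurable, $0<K_1\le a\le K_2$, and $\mathbf A=\nabla_\xi F$, where
$F:\Omega\times\R^n\to\R$ is measurable in $x$ and has the following properties for a.a.
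$x\in\Omega$:
\begin{itemize}
\item[(${\rm F}_1$)] $F(x,\cdot)$ is differentiable and strictly convex;
\item[(${\rm F}_2$)] $F(x,\lambda\xi)=|\lambda|^pF(x,\xi)$ and
$K_1|\xi|^p\le F(x,\xi)\le K_2|\xi|^p$ for all $\lambda\in\R$, $\xi\in\R^n$.
\end{itemize}
The prototype is the gradient flow of the $p$-Dirichlet integral in $L^q$,
\begin{equation}\label{model}
|u_t|^{q-2}u_t={\rm div}\big(|\nabla u|^{p-2}\nabla u\big).
\end{equation}

\begin{remark}
For $q=2$, Eq.~\eqref{model} is the parabolic $p$-Laplace equation. For $p=2$ it reads
$u_t=|\Delta u|^{\mu-1}\Delta u$ with $\mu=1/(q-1)$, the dual porous medium equation
\cite{BHV} or its fast diffusion counterpart. The case $q=p$ was mentioned by
Kilpel\"ainen and Lindqvist \cite{KL}. It was studied by Hynd and Lindgren
\cite{HL16,HL19} in connection with extremals of the Poincar\'e inequality.
\end{remark}

For linear parabolic equations with measurable coefficients, Harnack's inequality is due to
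Moser \cite{Mo} in divergence form and to Krylov and Safonov \cite{KS} in non-divergence
form. For the parabolic $p$-Laplace equation it takes an intrinsic form, in which the
waiting time depends on the solution. This was found by DiBenedetto \cite{DB} for $p>2$ and
by DiBenedetto and Kwong \cite{DK} for $\frac{2n}{n+1}<p<2$, and the lower bound on $p$ is
sharp. DiBenedetto, Gianazza and Vespri \cite{DGV08,DGV10} extended these results to
measurable coefficients. Equations in non-divergence form are treated in
\cite{AJ,KPS,KuS}. For doubly nonlinear equations with the time term $\partial_t(u^\mu)$ we
refer to \cite{BDGLS} and its bibliography. All of these equations are linear in $u_t$.

Much less is known when the nonlinearity acts on $u_t$. The existence theory is classical,
see Colli and Visintin \cite{CV} and Colli \cite{Co}, and Hynd \cite{Hy} obtained partial
regularity for systems of this type. The work closest to ours is \cite{HL19}. There Hynd
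and Lindgren point out the lack of a pointwise theory. For $q=p\ge2$ they prove that
viscosity solutions of \eqref{model} are Lipschitz in $x$ and H\"older continuous in $t$.
We are not aware of a Harnack inequality for \eqref{model} with any $q\ne2$.

Neither of the two standard methods applies directly. If the equation is tested with a
function of $u$, the time term is not an exact derivative, so the usual energy estimates
for truncations are not available. If $F$ is only measurable in $x$, one cannot touch the
solution by paraboloids. Moreover, some restriction on the structure is necessary: Chen and
Safonov \cite{CS} showed that the Harnack inequality fails already for $p=q=2$ if
$\mathbf A$ in \eqref{eq} is allowed to depend measurably on $t$.

Our purpose is to determine exactly for which $p$ and $q$ the Harnack inequality holds.
We use the following notion of solution.

\begin{definition}
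A \emph{solution} of Eq.~\eqref{eq} is a function
$u\in L^\infty_{\rm loc}(\Omega_T)\cap L^p_{\rm loc}(0,T;W^{1,p}_{\rm loc}(\Omega))$
with $u_t\in L^q_{\rm loc}(\Omega_T)$ such that
$$
\iint_{\Omega_T}\big\{a\,|u_t|^{q-2}u_t\,\varphi+\mathbf A(x,\nabla u)\cdot\nabla\varphi\big\}
\,dxdt=0\qquad\text{for all }\varphi\in C_0^\infty(\Omega_T).
$$
\end{definition}

We call $n,p,q,K_1,K_2$ the \emph{data}. The intrinsic time of a level $k>0$ and a radius
$r>0$ is
$$
\theta(k,r):=\big(k^{\,q-p}\,r^{\,p}\big)^{\frac1{q-1}} .
$$
We distinguish the \emph{degenerate} case $q\le p$, in which we include $q=p$, from the
\emph{singular} case $q>p$. Our condition on the exponents is
\begin{equation}\label{range}
(n-p)\,q<(n-1)\,p .
\end{equation}
It is automatic if $q\le p$ or $p\ge n$. Under \eqref{range} every solution has a
continuous representative (Lemma~\ref{cont}), to which pointwise values refer.

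\begin{theorem}\label{T1}
Assume \eqref{range}. There is $c\ge1$, depending only on the data, and for each $m\ge c$
there are $C,K\ge1$, depending only on the data and $m$, with the following property. Let
$u\ge0$ be a solution of Eq.~\eqref{eq}, let $u(x_0,t_0)\ge k>0$, $\rho>0$,
$\theta=\theta(k,\rho)$, and suppose that
\begin{equation}\label{room}
\overline B_{K\rho}(x_0)\times[t_0-K\theta,\,t_0+K\theta]\subset\Omega_T .
\end{equation}
Then $u\ge k/C$ in $B_\rho(x_0)\times[t_0+c\theta,\,t_0+m\theta]$. In particular, for
$k=u(x_0,t_0)$,
\begin{equation}\label{harnack}
u(x_0,t_0)\le C\inf_{B_\rho(x_0)}
u\Big(\cdot\,,\ t_0+c\,u(x_0,t_0)^{\frac{q-p}{q-1}}\rho^{\frac p{q-1}}\Big).
\end{equation}
\end{theorem}

In the singular case no waiting time is needed.

\begin{theorem}\label{T2}
Assume \eqref{range} and $q>p$. There are $\varepsilon\in(0,1)$ and $C,K\ge1$, depending
only on the data, with the following property. If $u\ge0$ is a solution of Eq.~\eqref{eq},
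$u(x_0,t_0)>0$, and \eqref{room} holds with $\theta=\theta(u(x_0,t_0),\rho)$, then
\begin{equation}\label{elliptic}
C^{-1}u(x_0,t_0)\le u(x,t)\le C\,u(x_0,t_0)
\qquad\text{for }x\in B_\rho(x_0),\quad |t-t_0|\le\varepsilon\theta .
\end{equation}
\end{theorem}

Condition \eqref{range} is also necessary, even for the prototype.

\begin{theorem}\label{T3}
Let $(n-p)q\ge(n-1)p$, so that $p<n$ and $q>p$. Then Eq.~\eqref{model} has a positive
solution $u\in C^1(\R^n\times\R)$ with $u(0,t)=\exp\big(-\frac{pt}{q-p}\big)$. Consequently
\eqref{harnack} and \eqref{elliptic} fail for every choice of the positive constants
$c,\varepsilon,C,K$.
\end{theorem}

\begin{remark}
For $q=2$, condition \eqref{range} is $p>\frac{2n}{n+1}$. For $p=2$ it is
$\mu>\frac{n-2}{n}$, where $\mu=1/(q-1)$. For $p<n$ it says that $q-1$ is below Serrin's
exponent $\frac{n(p-1)}{n-p}$, and this is how it enters the proof. The threshold does not
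depend on $K_2/K_1$, although \eqref{eq} does not conserve mass in general.
\end{remark}

\begin{remark}
Let $q>p$. If \eqref{range} holds, every solution in $\R^n\times\R$ that is bounded below is
constant: apply \eqref{elliptic} to $u-\inf u$ and let $\rho\to\infty$. By Theorem~\ref{T3},
this Liouville property fails when \eqref{range} does.
\end{remark}

We close with a description of the proof. Section~\ref{S2} contains an energy inequality for
the running maximum of a function in time. It shows that maxima and minima over time
intervals satisfy elliptic inequalities. In Section~\ref{S3} we deduce that a solution
spreads like an elliptic supersolution at every level whose intrinsic time is short compared
with the time available. Expansion of positivity is then proved in Section~\ref{S4} in the
degenerate case and in Section~\ref{S5} in the singular case. Theorems~\ref{T1} and~\ref{T2}
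are proved in Section~\ref{S6}, and Theorem~\ref{T3} in Section~\ref{S7}.

Several devices are borrowed. Intrinsic scaling is due to DiBenedetto. The covering argument
and the selection of points in Section~\ref{S6} are those of Krylov and Safonov \cite{KS}.
Envelopes that are monotone in time are familiar from the parabolic Aleksandrov estimate,
see \cite{IS}. The exponential change of variables in Section~\ref{S4} is adapted from
\cite{DGV08}. The passage from the forward to the elliptic inequality through a universal
upper bound follows the scheme of \cite{KPS}. The example in Section~\ref{S7} is modelled on
the eternal self-similar solutions of the fast diffusion equation, see \cite{Va}.

\section{Parabolic classes $\WW$ and running maxima}\label{S2}

We write $\LL w:={\rm div}\,\mathbf A(x,\nabla w)$, $q':=q/(q-1)$, $B_r:=B_r(0)$ and
$Q_{r,\tau}(y,s):=B_r(y)\times(s-\tau,s)$. The letter $\gamma$ denotes positive constants
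that depend only on the data and may change from line to line. Conditions (${\rm F}_1$),
(${\rm F}_2$) give
$$
\mathbf A(x,\xi)\cdot\xi\ge pK_1|\xi|^p,\qquad |\mathbf A(x,\xi)|\le\gamma|\xi|^{p-1},\qquad
\LL(\lambda w)=|\lambda|^{p-2}\lambda\,\LL w .
$$
If $u$ is a solution, then so is ${\rm const}\pm u$. Also,
\begin{equation}\label{scale}
k^{-1}u\big(y+rx,\ s+\theta(k,r)\,t\big)
\end{equation}
solves an equation of the form \eqref{eq} with the same data. We often state results for
$k=r=1$ and use them after this rescaling. A \emph{non-negative solution in a closed
cylinder} is a solution in a neighbourhood of the cylinder which is non-negative in the
cylinder.

\begin{definition}
Let $B$ be a ball and $I=[t_1,t_2]$. A function $w$ belongs to the class $\WW(B\times I)$ if
$w\in L^\infty(B\times I)\cap L^p(I;W^{1,p}(B))$, $w_t\in L^q(B\times I)$, and the
distribution $\LL w$ belongs to $L^{q'}(B\times I)$.
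\end{definition}

Solutions in $\overline B\times I$ belong to this class, and they remain in it after the
addition of a smooth function of $t$. For $w\in\WW(B\times I)$ and a.a. $t\in I$ we have
\begin{equation}\label{slice}
\int_{B\times\{t\}}\mathbf A(x,\nabla w)\cdot\nabla\varphi\,dx=-\int_{B\times\{t\}}\LL w\;\varphi\,dx
\qquad\text{for all }\varphi\in W^{1,p}_0(B)\cap L^\infty(B).
\end{equation}
We use the representative for which $w(x,\cdot)$ is absolutely continuous on $I$ for a.a.
$x$. Thus $w(\cdot,t)$ is defined for every $t\in I$. Bounds for $w$ in a cylinder are
understood to hold for a.a. $x$ and all $t$.

The central step in the proof of Theorem~\ref{T1} is the following expansion of positivity.
What matters in it is the inequality $\theta(\eta_*,L)\ge2$: the new pair of level and
radius has a longer intrinsic time than the old one.

\begin{theorem}\label{step}
Assume \eqref{range}. There are $K_*\ge L\ge2$, $b_*>0$ and $\eta_0,\eta_*\in(0,1)$,
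depending only on the data and satisfying $\theta(\eta_*,L)\ge2$, with the following
property. If $u$ is a non-negative solution in $\overline B_{K_*}\times[0,b_*]$ and
$u(\cdot,0)\ge1$ in $B_1$, then
$$
u\ge\eta_0\ \text{ in }B_{1/2}\times[0,b_*],\qquad u(\cdot,b_*)\ge\eta_*\ \text{ in }B_L .
$$
\end{theorem}

The proof is given in Sections~\ref{S4} and~\ref{S5}. It rests on the next three properties
of the class $\WW$. Set $E(h):=\int_BF(x,\nabla h)\,dx$.

\begin{lemma}\label{energy}
Let $w\in\WW(B\times I)$ and $h\in W^{1,p}(B)\cap L^\infty(B)$. Suppose that
$w(\cdot,t_1)\le h$ and that $(w(\cdot,t)-h)_+\in W_0^{1,p}(B)$ for a.a. $t$. Put
$$
W(x,t):=\max\Big\{h(x),\ \max_{t_1\le s\le t}w(x,s)\Big\}.
$$
Then $0\le W_t\in L^q(B\times I)$, and
\begin{equation}\label{contact}
w=W>h,\qquad w_t=W_t\qquad\text{a.e. on }\{W_t>0\}.
\end{equation}
Moreover, $W(\cdot,t_2)-h\in W_0^{1,p}(B)$ and
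\begin{equation}\label{en}
E\big(W(\cdot,t_2)\big)+\iint_{B\times I}\LL w\;W_t\,dxdt\le E(h).
\end{equation}
\end{lemma}

\begin{proof}
For a.a. $x$ the function $W(x,\cdot)$ is non-decreasing and absolutely continuous, and
$W(x,t_1)=h(x)$. It is locally constant where $W>w$. Its derivative equals $w_t$ a.e. where
$W=w$, and vanishes a.e. where $W=h$. This gives \eqref{contact} and $W_t\in L^q$.

Put $f:=\LL w$ and divide $I$ into $N$ consecutive intervals $I_1,\dots,I_N$ of equal length
$\tau$. Choose $s_i\in I_i$ such that $w(\cdot,s_i)\in W^{1,p}(B)$, identity \eqref{slice}
holds at $t=s_i$, and
$$
\int_{I_i}\|f(\cdot,t)-f(\cdot,s_i)\|_{L^{q'}(B)}^{q'}\,dt\le
\frac1\tau\int_{I_i}\int_{I_i}\|f(\cdot,t)-f(\cdot,s)\|_{L^{q'}(B)}^{q'}\,dtds .
$$
Let $f^N(\cdot,t):=f(\cdot,s_i)$ for $t\in I_i$. By the continuity of translations in
$L^{q'}$, we have $f^N\to f$ in $L^{q'}(B\times I)$ as $N\to\infty$.

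Define $s_0:=t_1$, $W_0:=h$, $W_i:=\max\{W_{i-1},w(\cdot,s_i)\}$ and
$\varphi_i:=W_i-W_{i-1}$. We may assume that $(w(\cdot,s_i)-h)_+\in W^{1,p}_0(B)$ for
$i\ge1$. Since $0\le\varphi_i\le(w(\cdot,s_i)-h)_+$, the function $\varphi_i$ is admissible
in \eqref{slice}. Almost everywhere in $B$,
$$
F(x,\nabla W_i)-F(x,\nabla W_{i-1})\le\mathbf A\big(x,\nabla w(x,s_i)\big)\cdot\nabla\varphi_i .
$$
Indeed, on $\{\varphi_i>0\}$ we have $\nabla W_i=\nabla w(\cdot,s_i)$ and this is convexity,
while on $\{\varphi_i=0\}$ both sides vanish. We integrate, use \eqref{slice} and sum over
$i$. With $g^N(\cdot,t):=\varphi_i/\tau$ for $t\in I_i$, the result is
\begin{equation}\label{disc}
E(W_N)+\iint_{B\times I}f^Ng^N\,dxdt\le E(h).
\end{equation}

As $W_{i-1}\ge w(\cdot,s_{i-1})$, we have $\varphi_i\le\int_{s_{i-1}}^{s_i}|w_t|\,dt$. Hence
$\|g^N\|_{L^q}\le2\|w_t\|_{L^q}$. By the uniform continuity of $w(x,\cdot)$, the integrals
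$\int_{t_1}^tg^N(x,s)\,ds$ converge boundedly to $W(x,t)-h(x)$. Therefore $g^N\to W_t$
weakly in $L^q$, and the integral in \eqref{disc} converges to the one in \eqref{en}.
Finally, $W_N-h$ is bounded in $W^{1,p}_0(B)$ by \eqref{disc}, and it converges a.e. to
$W(\cdot,t_2)-h$. The weak lower semicontinuity of $E$ completes the proof.
\end{proof}

\begin{lemma}\label{comp}
Let $0\le v\in\WW(B\times I)$, and let $h\in W^{1,p}_0(B)\cap L^\infty(B)$ satisfy
$\LL h\in L^\infty(B)$. If $v(\cdot,t_1)\ge h$ and $\LL v\le\LL h$ a.e. on
$\{v<h,\ v_t<0\}$, then $v\ge h$ in $B\times I$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{energy} to $-v$ and $-h$. The boundary condition holds because
$0\le(h-v)_+\le h_+$. Put $\varphi:=W(\cdot,t_2)+h=\int_IW_t\,dt$. By \eqref{contact},
$\LL(-v)\ge\LL(-h)$ a.e. on $\{W_t>0\}$. Hence \eqref{en} gives
$$
E(-h+\varphi)\le E(-h)-\int_B\LL(-h)\,\varphi\,dx
=E(-h)+\int_B\mathbf A(x,-\nabla h)\cdot\nabla\varphi\,dx .
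$$
Strict convexity forces $\nabla\varphi=0$. Since $\varphi\in W^{1,p}_0(B)$, we get
$\varphi=0$, which is the assertion.
\end{proof}

\begin{lemma}\label{env}
Let $w\in\WW(B\times I)$, $w(\cdot,t_1)\le0$, and $\LL w\ge-\kappa$ a.e. on $\{w_t>0\}$,
where $\kappa\ge0$ is a constant. Then $M(x):=\max_{t\in I}w_+(x,t)$ belongs to
$W^{1,p}_{\rm loc}(B)$, and $\LL M\ge-\kappa$ weakly in $B$.
\end{lemma}

\begin{proof}
Fix a ball $B'\Subset B$. Take a Lipschitz function $h_0\ge0$ that vanishes in $B'$ and
exceeds $\|w\|_{L^\infty}$ near $\partial B$. By Lemma~\ref{energy} with $h=h_0$, the
function $M_0:=\max\{h_0,M\}$ belongs to $W^{1,p}(B)$. It equals $M$ in $B'$.

Let $0\le\varphi\in C_0^\infty(B')$, and apply Lemma~\ref{energy} again with
$h=(M_0-\varphi)_+$. For this choice $W(\cdot,t_2)=M_0$, so
$$
E(M_0)\le E(h)+\kappa\int_B(M_0-h)\,dx\le E(M_0-\varphi)+\kappa\int_B\varphi\,dx .
$$
Replace $\varphi$ by $\epsilon\varphi$, divide by $\epsilon$ and let $\epsilon\to0$. This
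gives $\int_B\mathbf A(x,\nabla M)\cdot\nabla\varphi\,dx\le\kappa\int_B\varphi\,dx$.
\end{proof}

\section{Auxiliary material and local estimates}\label{S3}

In Sections~\ref{S3}--\ref{S6} we assume \eqref{range}. It is equivalent to each of the
inequalities
\begin{equation}\label{range2}
(n-p)(q-1)<n(p-1),\qquad\qquad n(q-p)<p(q-1).
\end{equation}

\subsection{Auxiliary propositions}

We need the following classical elliptic estimates.

\begin{lemma}\label{ell}
Let $z\in W^{1,p}_{\rm loc}(B_{2R})$ be non-negative and bounded, let $\kappa\ge0$, and put
$\kappa_R:=(\kappa R^p)^{1/(p-1)}$.
\begin{itemize}
\item[\rm(a)] If $\LL z\ge-\kappa$, then
$\displaystyle\esssup_{B_R}z\le\gamma\Big(R^{-n}\int_{B_{2R}}z^p\,dx\Big)^{1/p}+\gamma\kappa_R$.
\item[\rm(b)] If $\LL z\le\kappa$, $s>0$ and $(n-p)s<n(p-1)$, then
$$
\Big(\frac1{|B_R|}\int_{B_R}z^s\,dx\Big)^{1/s}\le\gamma(s)\Big(\essinf_{B_R}z+\kappa_R\Big).
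$$
\end{itemize}
In addition, every $z\in W_0^{1,p}(B_1)$ with $|\LL z|\le1$ satisfies $|z|\le\gamma$.
\end{lemma}

Parts (a) and (b) are the local maximum principle and the weak Harnack inequality of
Trudinger \cite[Theorems~1.2 and~1.3]{Tr}, applied to $z+\kappa_R$. For the last assertion
see \cite[Chap.~4, \S7]{LU}. By \eqref{range2}, the exponent $s=q-1$ is admissible in (b).

\begin{lemma}\label{profile}
There are $c_0,\mu\in(0,1)$, depending only on the data, and $\phi\in W_0^{1,p}(B_1)$ such
that $0\le\phi\le1$, $\LL\phi=-\mu\mathbf 1_{B_{1/2}}$, and $\phi\ge2c_0$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
Let $z$ minimize $E(z)-\int_{B_{1/2}}z\,dx$ in $W^{1,p}_0(B_1)$. Then $z\ge0$,
$\LL z=-\mathbf 1_{B_{1/2}}$, and $z\le\gamma$. Comparison with a small multiple of a fixed
cut-off function shows that the minimum is at most $-1/\gamma$. Thus
$\int_{B_{1/2}}z\,dx\ge1/\gamma$. Since $z\le\gamma$, also
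$\int_{B_{1/2}}z^{q-1}dx\ge1/\gamma$. By Lemma~\ref{ell}(b), $z\ge1/\gamma$ in $B_{1/2}$.
Take for $\phi$ a small multiple of $z$.
\end{proof}

Next we give a version of the Krylov--Safonov covering lemma. Fix $k>0$. A
\emph{$k$-cylinder of radius $r$} is a set $Q=Q_{r,\theta}(y,s)$ with $\theta=\theta(k,r)$.
For $0<b<m$ put
$$
Q^{b,m}:=B_r(y)\times(s+b\theta,\,s+m\theta).
$$
Given $\nu\in(0,1)$ and a measurable set $G$, we say that $Q$ is \emph{filled by $G$} if
$|Q\setminus G|\le\nu|Q|$.

\begin{lemma}\label{cover}
For $\nu\in(0,1)$ and $b>0$ there are $m>b$ and $\epsilon_0>0$, depending only on
$n,p,q,\nu,b$, with the following property. Let $G\subset\R^{n+1}$ be bounded and
measurable, and suppose that no $k$-cylinder of radius $r_0$ is filled by $G$. Let $V$ be
the union of the sets $Q^{b,m}$ over all filled $k$-cylinders $Q$ of radius less than $r_0$.
Then $|V|\ge(1+\epsilon_0)|G|$.
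\end{lemma}

\begin{proof}
Let $\mathcal F$ be the family of these filled cylinders and let $U$ be their union. By
Lebesgue's density theorem for $k$-cylinders, $|G\setminus U|=0$. Increasing the radius with
$(y,s)$ fixed, we see by continuity that each member of $\mathcal F$ lies in a member $Q$
with $|Q\setminus G|=\nu|Q|$. Vitali's selection among the latter gives disjoint cylinders
$Q_i$ such that $|U|\le\gamma\sum|Q_i|$, with $\gamma$ independent of $k$. Hence
$|U|\le\gamma\nu^{-1}|U\setminus G|$, and so
\begin{equation}\label{ink}
|U|\ge(1+\nu/\gamma)\,|G| .
\end{equation}

Fix $x$, and let $U_x,V_x\subset\R$ be the sections of $U,V$. Any compact set
$H\subset U_x$ is covered by finitely many intervals $J_i=(s_i-\theta_i,\,s_i+m\theta_i)$
that come from cylinders of $\mathcal F$ whose base contains $x$. In a minimal such cover no
point lies in more than two intervals. Put $J:=\bigcup J_i$. Since
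$(s_i+b\theta_i,\,s_i+m\theta_i)\subset V_x$,
$$
|J\setminus V_x|\le\frac{b+1}{m+1}\sum_i|J_i|\le2\,\frac{b+1}{m+1}\,|J| .
$$
For large $m$ it follows that $|V_x|\ge\big(1-2\frac{b+1}{m+1}\big)|U_x|$. Integrate in $x$,
use \eqref{ink}, and fix $m$ sufficiently large.
\end{proof}

\subsection{Propagation of lower bounds}

The first lemma carries a lower bound forward in time.

\begin{lemma}\label{persist}
There is $\delta>0$, depending only on the data, with the following property. If $u$ is a
non-negative solution in $\overline B_1\times[0,t_*]$ and $u(\cdot,0)\ge1$ in $B_1$, then
for $j=0,1,\dots$
$$
u(\cdot,t)\ge2^{-j}c_0\ \text{ in }B_{1/2},\qquad
0\le t\le\min\Big\{t_*,\ \delta\sum_{i=0}^j\theta(2^{-i},1)\Big\}.
$$
\end{lemma}

\begin{proof}
Let $\delta:=c_0K_1^{1/(q-1)}$ and let $\phi$ be as in Lemma~\ref{profile}. We show that
$u(\cdot,s)\ge k\phi$ implies $u\ge\frac k2\phi$ in $B_1\times I$, where
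$I:=[s,s+\delta\theta(k,1)]\cap[0,t_*]$. The lemma then follows by taking
$k=1,\frac12,\dots,2^{-j}$ in turn.

Define $\lambda>0$ by $K_1\lambda^{q-1}=k^{p-1}$, and put $v:=u+\lambda(t-s)$. Where $v_t<0$
we have $u_t<-\lambda$, so the equation gives $\LL v\le-k^{p-1}\le\LL(k\phi)$. By
Lemma~\ref{comp}, $u\ge k\phi-\lambda(t-s)$. For $t\in I$ we have $\lambda(t-s)\le c_0k$,
and therefore $u\ge\frac k2\phi$ in $B_{1/2}\times I$.

Outside $B_{1/2}$ we have $\LL(\frac k2\phi)=0$, and $\LL u\le0$ where $u_t<0$. So
Lemma~\ref{comp} applies once more, now to $u$ and $\frac k2\phi$. It gives
$u\ge\frac k2\phi$ in all of $B_1\times I$.
\end{proof}

The second lemma carries a lower bound outward in space. It is essential that $c_1$ does not
depend on $\ell$.

\begin{lemma}\label{spread}
There is $c_1\in(0,1)$, depending only on the data, and for each $\ell\ge1$ there is
$\Lambda(\ell)\ge1$, depending only on the data and $\ell$, with the following property. Let
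$I=[t-\Lambda(\ell)\theta(k,r),\,t]$, and let $0\le v\in\WW(B_{2\ell r}\times I)$ satisfy
\begin{equation}\label{super}
\LL v\le K_2\,(v_t)_+^{\,q-1}\quad\text{a.e.}
\end{equation}
If $v\ge k$ in $B_r\times I$, then $v(\cdot,t)\ge c_1\ell^{-\frac n{q-1}}\,k$ in
$B_{\ell r}$.
\end{lemma}

\begin{proof}
After a translation, $I=[0,\tau]$ with $\tau=\Lambda\theta(k,r)$. Put
$w(x,s):=ks/\tau-v(x,s)$. Then $w(\cdot,0)\le0$. Where $w$ has positive time derivative,
$\LL w\ge-\kappa$ with $\kappa:=K_2(k/\tau)^{q-1}$. Let $M$ be as in Lemma~\ref{env} and put
$z:=k-M$. Then
$$
0\le z\le k,\qquad z=k\ \text{ in }B_r,\qquad \LL z\le\kappa\ \text{ in }B_{2\ell r},
\qquad v(\cdot,\tau)\ge z .
$$
Lemma~\ref{ell}(b) with $s=q-1$ and $R=\ell r$ yields
$$
k\,\ell^{-\frac n{q-1}}\le\gamma\essinf_{B_{\ell r}}z
+\gamma k\,\big(\ell^{\,p}\Lambda^{1-q}\big)^{\frac1{p-1}} .
$$
Choose $\Lambda$ so large that the last term is at most half of the left-hand side.
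\end{proof}

\subsection{A De Giorgi type lemma}

\begin{lemma}\label{DG}
There is $\nu\in(0,\frac12)$, depending only on the data, with the following property. Let
$u$ be a non-negative solution in the closure of $Q=Q_{r,\theta(k,r)}(y,s)$. If
$|Q\cap\{u<k\}|\le\nu|Q|$, then $u(\cdot,s)\ge k/2$ in $B_{r/2}(y)$.
\end{lemma}

\begin{proof}
By \eqref{scale} we may take $k=1$ and $Q=B_1\times(-1,0)$. Put $w:=1+t-u$. Then $w\le1$,
$w(\cdot,-1)\le0$, and
\begin{equation}\label{Lw}
\LL w=a\,|w_t-1|^{q-2}(w_t-1)\ge\gamma^{-1}w_t^{\,q-1}-\gamma\qquad\text{a.e. on }\{w_t>0\}.
\end{equation}
Apply Lemma~\ref{energy} with a fixed Lipschitz function $h\ge0$ that vanishes in $B_{3/4}$
and equals $1$ near $\partial B_1$. From \eqref{contact}, \eqref{en} and \eqref{Lw},
$$
\iint_QW_t^{\,q}\,dxdt\le\gamma+\gamma\iint_QW_t\,dxdt .
$$
Hence $\|W_t\|_{L^q(Q)}\le\gamma$. Almost everywhere on $\{W_t>0\}$ we have $w>0$, and thus
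$u<1$. With $M:=\max_tw_+$, H\"older's inequality gives
$$
\int_{B_{3/4}}M\,dx\le\iint_QW_t\,dxdt\le\gamma\,\nu^{1/q'} .
$$
By \eqref{Lw} and Lemma~\ref{env}, $\LL M\ge-\gamma$. Also $0\le M\le1$. We use
Lemma~\ref{ell}(a) in balls of radius $R\le1/8$ centred in $B_{1/2}$, and obtain
$$
\esssup_{B_{1/2}}M\le\gamma\big(R^{-n}\nu^{1/q'}\big)^{1/p}+\gamma R^{\frac p{p-1}} .
$$
Choose first $R$ and then $\nu$ so that the right-hand side is at most $1/2$. Since
$u(\cdot,0)\ge1-M$, the lemma follows.
\end{proof}

From now on $\nu$ denotes the number in Lemma~\ref{DG}.

\section{Expansion of positivity in the degenerate case}\label{S4}

We prove Theorem~\ref{step} for $q\le p$. Here any $L\ge2$ may be prescribed, with $K_*=2L$
and the remaining constants depending also on $L$. The required inequality holds for every
$\eta_*\in(0,1)$, because $\theta(\eta_*,L)\ge L^{p/(q-1)}\ge2$. Put
$\Lambda:=\Lambda(2L)$ and $\lambda:=c_1(2L)^{-n/(q-1)}$.

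\smallskip
\textsl{The case $q=p$.} The intrinsic time does not depend on the level. Set
$b_*:=\Lambda\theta(1,\frac12)$ and fix an integer $j\ge b_*/\delta$. By
Lemma~\ref{persist}, $u\ge\eta_0:=2^{-j}c_0$ in $B_{1/2}\times[0,b_*]$. Lemma~\ref{spread}
with $r=\frac12$ and $\ell=2L$ gives $u(\cdot,b_*)\ge\eta_*:=\lambda\eta_0$ in $B_L$.

\smallskip
\textsl{The case $q<p$.} Let $\alpha:=\frac{q-1}{p-q}$, so that
$\theta(2^{-j},1)=2^{j/\alpha}$. Given $t\ge0$, apply Lemma~\ref{persist} with the least
$j\ge0$ for which $\delta2^{j/\alpha}\ge t$. We obtain $k_0\in(0,1)$, depending only on the
data, such that
\begin{equation}\label{decay}
u(\cdot,t)\ge k_0(1+t)^{-\alpha}\quad\text{in }B_{1/2}
\end{equation}
for as long as $u$ is a non-negative solution. Put $\tau_*:=\Lambda\theta(k_0,\frac12)$,
$b_*:=e^{\tau_*}-1$, and
$$
v(x,\tau):=e^{\alpha\tau}u(x,e^\tau-1),\qquad 0\le\tau\le\tau_* .
$$
Then $v\in\WW(B_{2L}\times[0,\tau_*])$ and $u_t=e^{-(\alpha+1)\tau}(v_\tau-\alpha v)$. Since
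$\alpha(p-1)=(\alpha+1)(q-1)$ and $v\ge0$,
$$
\LL v=a\,|v_\tau-\alpha v|^{q-2}(v_\tau-\alpha v)\le K_2\,(v_\tau)_+^{\,q-1}.
$$
By \eqref{decay}, $v\ge k_0$ in $B_{1/2}\times[0,\tau_*]$. Lemma~\ref{spread} gives
$v(\cdot,\tau_*)\ge\lambda k_0$ in $B_L$. Thus Theorem~\ref{step} holds with
$\eta_0:=k_0e^{-\alpha\tau_*}$ and $\eta_*:=\lambda\eta_0$. \qed

\section{Expansion of positivity in the singular case}\label{S5}

Now let $q>p$. The series in Lemma~\ref{persist} converges, so that lemma gives positivity
only for a bounded time. We prolong this time by moving the lower bound to a much larger
ball.

By the second inequality in \eqref{range2},
$$
\theta\big(c_1\ell^{-\frac n{q-1}},\,\ell\big)^{q-1}
=c_1^{\,q-p}\,\ell^{\,p-\frac{n(q-p)}{q-1}}\to\infty\qquad\text{as }\ell\to\infty .
$$
So we can fix $\ell\ge2$ and $0<\lambda\le c_1\ell^{-n/(q-1)}$, depending only on the data,
with $\theta(\lambda,\ell)=2$. Put $\Lambda:=\Lambda(\ell)$. Let $u$ be a non-negative
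solution in $\overline B_{2\ell r}\times[s,t]$. Applying Lemma~\ref{spread} on every
subinterval of length $\Lambda\theta(k,r)$, we find that
\begin{equation}\label{move}
u\ge k\ \text{ in }B_r\times[s,t]\quad\Longrightarrow\quad
u\ge\lambda k\ \text{ in }B_{\ell r}\times[s+\Lambda\theta(k,r),\,t].
\end{equation}

\textsl{Claim.} Given $k,t>0$, there are $k'\in(0,k)$ and $r'\ge2$, depending only on the
data, $k$ and $t$, such that
\begin{equation}\label{gain}
\theta(k',r')=t/\Lambda
\end{equation}
and the following holds. If $u$ is a non-negative solution in $\overline B_{2r'}\times[0,t]$
and $u\ge k$ in $B_{1/2}\times[0,t]$, then $u(\cdot,t)\ge k'$ in $B_{r'}$.

\smallskip
Indeed, $\theta(k,\frac12)\to0$ as $k\to0$. After decreasing $k$ we may therefore assume
that $2^j\theta(k,\frac12)=t/\Lambda$ for an integer $j\ge2$. Apply \eqref{move} $j$ times,
starting with $r=\frac12$ and $s=0$. Each application doubles the intrinsic time, so the
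total delay is
$$
\Lambda\,\theta(k,\tfrac12)\,(1+2+\dots+2^{j-1})<t .
$$
The claim follows with $k':=\lambda^jk$ and $r':=\ell^j/2$.

\smallskip
The right-hand side of \eqref{gain} does not depend on $k$, however small $k$ is. This
allows us to iterate. Define $t_i:=\delta(1+\delta/\Lambda)^i$ and $k_0:=c_0$. Once $k_i$ is
defined, let $k_i',r_i'$ be given by the Claim for $k_i$ and $t_i$, and put
$k_{i+1}:=c_0k_i'$. Fix $N$ with $t_N\ge2\Lambda$, and set
$$
b_*:=t_N,\qquad K_*:=2\max_{i\le N}r_i' .
$$
All these numbers depend only on the data.

Let $u$ be as in Theorem~\ref{step}. We show by induction that
\begin{equation}\label{ind}
u\ge k_i\quad\text{in }B_{1/2}\times[0,t_i],\qquad i=0,\dots,N .
\end{equation}
For $i=0$ this is Lemma~\ref{persist} with $j=0$. Suppose that it holds for some $i<N$. By
the Claim, $u(\cdot,t_i)\ge k_i'$ in $B_{r_i'}$. The rescaled Lemma~\ref{persist} gives
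$u\ge c_0k_i'=k_{i+1}$ in $B_{r_i'/2}$ for
$$
t_i\le t\le t_i+\delta\,\theta(k_i',r_i')=(1+\delta/\Lambda)\,t_i=t_{i+1}.
$$
Since $k_{i+1}<k_i$, this proves \eqref{ind}. One more application of the Claim gives
$u(\cdot,b_*)\ge k_N'$ in $B_{r_N'}$. Thus Theorem~\ref{step} holds with $\eta_0:=k_N$,
$\eta_*:=k_N'$ and $L:=r_N'$, because $\theta(\eta_*,L)=t_N/\Lambda\ge2$. \qed

\section{Harnack inequalities}\label{S6}

\subsection{From measure to pointwise bounds}

Fix the constants of Theorem~\ref{step}, and define $\beta>0$ and $\sigma$ by
$$
\eta_*=L^{-\beta},\qquad \sigma:=\frac{p-\beta(q-p)}{q-1}.
$$
Then $\theta(R^{-\beta},R)=R^\sigma$ for all $R>0$. In particular $L^\sigma\ge2$, and
therefore $\sigma>0$.

\begin{lemma}\label{power}
There is $b_0>0$, depending only on the data, and for each $m>b_0$ there are $\eta\in(0,1)$
and $K\ge1$, depending only on the data and $m$, with the following property. Let $R\ge1$
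and let $u$ be a non-negative solution in $\overline B_{KR}\times[0,KR^\sigma]$. If
$u(\cdot,0)\ge1$ in $B_1$, then
$$
u\ge\eta R^{-\beta}\quad\text{in }B_R\times[b_0R^\sigma,\,mR^\sigma].
$$
\end{lemma}

\begin{proof}
Let $t_j:=b_*\sum_{0\le i<j}L^{i\sigma}$. As long as the cylinders
$\overline B_{K_*L^j}\times[0,t_{j+1}]$ are available, repeated use of Theorem~\ref{step}
gives
$$
u(\cdot,t_j)\ge L^{-j\beta}\ \text{ in }B_{L^j},\qquad
u\ge\eta_0L^{-j\beta}\ \text{ in }B_{L^j/2}\times[t_j,t_{j+1}].
$$
Put $b_0:=2^{\sigma+1}b_*$. Given $t\in[b_0R^\sigma,mR^\sigma]$, choose $j$ with
$t\in[t_j,t_{j+1}]$. From $t_{j+1}\le2b_*L^{j\sigma}$ we get $L^j\ge2R$. In particular
$j\ge1$, and $t_j\ge b_*L^{(j-1)\sigma}$ gives $L^j\le L(m/b_*)^{1/\sigma}R$. These two
bounds yield the assertion for suitable $\eta$ and $K$.
\end{proof}

\begin{lemma}\label{measure}
There is $b>0$, depending only on the data, and for each $m>b$ there are $\eta\in(0,1)$ and
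$K\ge3$, depending only on the data and $m$, with the following property. Let $R\ge1$, let
$u$ be a non-negative solution in $\overline B_{KR}\times[-KR^\sigma,KR^\sigma]$, and put
$\Gamma_0:=B_1\times(-1,0)$. If $|\Gamma_0\cap\{u\ge1\}|\ge\nu|\Gamma_0|$, then
$$
u\ge\eta R^{-\beta}\quad\text{in }B_R\times[bR^\sigma,\,mR^\sigma].
$$
\end{lemma}

\begin{proof}
\textsl{Step 1.} We show that there are $\eta_1,r_1\in(0,1)$, depending only on the data,
and a point $(y,s)\in B_2\times(-1,1)$ such that
\begin{equation}\label{ball}
u(\cdot,s)\ge\eta_1\quad\text{in }B_{r_1}(y).
\end{equation}
Put $b_1:=2^\sigma\theta(\frac12,\frac12)\,b_0$. Let $m_1>b_1$ and $\epsilon_0$ be given by
Lemma~\ref{cover} for $\nu$ and $b_1$. Suppose that a $k$-cylinder
$Q=Q_{r,\theta(k,r)}(y,s)$ is filled by a subset of $\{u\ge k\}$. By Lemma~\ref{DG},
\begin{equation}\label{top}
u(\cdot,s)\ge k/2\quad\text{in }B_{r/2}(y).
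\end{equation}
Apply Lemma~\ref{power} with $R=2$, rescaled to the level $k/2$ and the radius $r/2$. It
gives
\begin{equation}\label{stack}
u\ge\xi k\quad\text{in }Q^{b_1,m_1},
\end{equation}
where $\xi\in(0,1)$ depends only on the data. Both steps are justified if $u$ is a
non-negative solution in
\begin{equation}\label{need}
\overline B_{\gamma r}(y)\times[s-\gamma\theta(k,r),\,s+\gamma\theta(k,r)].
\end{equation}

Fix $N$ with $(1+\epsilon_0)^N\nu|\Gamma_0|>|B_2\times(-1,1)|$. For $j=0,\dots,N$ put
$$
k_j:=\xi^j,\qquad \Gamma_j:=B_{1+j/N}\times(-1,\,j/N),\qquad G_j:=\Gamma_j\cap\{u\ge k_j\}.
$$
Only finitely many levels occur. So we can fix $r_0\in(0,1)$, depending only on the data,
such that the following holds for every $j<N$ and every $k_j$-cylinder $Q$ of radius
$r\le r_0$ that meets $\Gamma_j$: its vertex $(y,s)$ and the set $Q^{b_1,m_1}$ lie in
$\Gamma_{j+1}$, and the set \eqref{need} lies in $B_3\times(-2,2)$.

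Suppose that for every $j<N$ no $k_j$-cylinder of radius $r_0$ is filled by $G_j$. Then
\eqref{stack} and Lemma~\ref{cover} give $|G_{j+1}|\ge(1+\epsilon_0)|G_j|$ for all $j<N$.
Hence $|G_N|>|\Gamma_N|$, which is impossible. So for some $j<N$ there is a filled
$k_j$-cylinder of radius $r_0$. Now \eqref{top} gives \eqref{ball} with $\eta_1:=\xi^N/2$
and $r_1:=r_0/2$.

\smallskip
\textsl{Step 2.} Put $\vartheta:=\theta(\eta_1,r_1)(3/r_1)^\sigma$ and $b:=b_0\vartheta+1$.
Starting from \eqref{ball}, apply the rescaled Lemma~\ref{power} with $3R/r_1$ in place of
$R$ and $(m+1)/\vartheta$ in place of $m$. For suitable $\eta$ and $K$ we obtain
$$
u\ge\eta R^{-\beta}\quad\text{in }B_{3R}(y)\times[s+b_0\vartheta R^\sigma,\ s+(m+1)R^\sigma].
$$
Since $|y|<2$, $|s|<1$ and $R\ge1$, this set contains $B_R\times[bR^\sigma,mR^\sigma]$.
\end{proof}

We can now justify the use of pointwise values.

\begin{lemma}\label{cont}
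Every solution of Eq.~\eqref{eq} has a continuous representative.
\end{lemma}

\begin{proof}
Let $\mu_+$ and $\mu_-$ be the essential upper and lower limits of $u$ at a point
$(x_0,t_0)$. It suffices to show that they coincide. Suppose that $k:=(\mu_+-\mu_-)/2>0$,
and let $\epsilon>0$. The functions $u-\mu_-+\epsilon$ and $\mu_++\epsilon-u$ are
non-negative solutions near $(x_0,t_0)$. Each has essential lower limit $\epsilon$ at this
point, and their sum exceeds $2k$.

Take $r$ small and $\theta=\theta(k,r)$. One of the two functions is at least $k$ on half of
$Q_{r,\theta}(x_0,t_0-2b\theta)$. By the rescaled Lemma~\ref{measure} with $R=1$ and $m=3b$,
that function is at least $\eta k$ in a neighbourhood of $(x_0,t_0)$. Thus
$\epsilon\ge\eta k$, which is false for small $\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

By \eqref{scale} we may assume that $(x_0,t_0)=(0,0)$ and $k=\rho=1$. For $j=0,1,\dots$ put
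$$
k_j:=(5/4)^j,\qquad l_j:=\tfrac58k_j,\qquad r_j:=k_j^{-1/\beta},\qquad
\theta_j:=\theta(l_j,r_j)=\theta(\tfrac58,1)\,r_j^\sigma .
$$
Since $\sigma>0$, the number $D:=\sum_j(r_j+\theta_j)$ is finite. It depends only on the
data. We take $K\ge D$.

Starting from $(x_0,t_0)$, we select points with $u(x_j,t_j)\ge k_j$. Given $(x_j,t_j)$, put
$Q_j:=Q_{r_j,\theta_j}(x_j,t_j)$. If $u>k_{j+1}$ at some point of $Q_j$, take that point as
$(x_{j+1},t_{j+1})$. All the $Q_j$ lie in the compact set $\overline B_D\times[-D,0]$, on
which $u$ is bounded. So the selection stops, and for some $j$
$$
u(x_j,t_j)\ge k_j,\qquad u\le k_{j+1}=2l_j\ \text{ in }Q_j .
$$

The function $v:=2l_j-u$ is a non-negative solution in $\overline Q_j$, and
$v(x_j,t_j)\le k_j/4<l_j/2$. Thus the conclusion of Lemma~\ref{DG} fails for $v$ at the
level $l_j$. Hence so does its hypothesis, that is,
$$
|Q_j\cap\{u>l_j\}|>\nu|Q_j| .
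$$

Put $\vartheta:=\theta(\frac58,1)(D+1)^\sigma$ and $c:=\max\{1,b\vartheta\}$, and let
$m\ge c$. Apply Lemma~\ref{measure}, rescaled to $Q_j$ and the level $l_j$, with
$R:=(D+1)/r_j$ and with $(m+D)/\vartheta$ in place of $m$. The quantities
$$
r_jR=D+1,\qquad \theta_jR^\sigma=\vartheta,\qquad l_jR^{-\beta}=\tfrac58(D+1)^{-\beta}
$$
do not depend on $j$. Therefore \eqref{room} provides the cylinder required by the lemma, if
$K$ is large in terms of the data and $m$. We conclude that
$$
u\ge\tfrac58\,\eta\,(D+1)^{-\beta}\quad\text{in }B_{D+1}(x_j)\times[t_j+b\vartheta,\ t_j+m+D].
$$
Since $|x_j|\le D$ and $-D\le t_j\le0$, this set contains $B_1\times[c,m]$. \qed

\begin{remark}
With other constants $c',C'>0$ in place of $c,C$, inequality \eqref{harnack} holds as soon
as $\overline B_{2\rho}(x_0)\times[t_0-\theta,\,t_0+(c'+1)\theta]\subset\Omega_T$. To see
this, normalize as above and take $m=2c$. Fix $L\ge\max\{2,K\}$ so large that
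$\theta':=\theta(1,1/L)\le1/K$. Theorem~\ref{T1} with radius $1/L$ gives $u\ge1/C$ in
$B_{1/L}\times[c\theta',2c\theta']$. If $q\le p$, Section~\ref{S4} with this $L$ extends the
lower bound to $B_1$ at a later time. If $q>p$, use Lemma~\ref{spread} with $\ell=L$ at the
time $2c\theta'$, at a level $k\le1/C$ so small that $\Lambda(L)\theta(k,1/L)\le c\theta'$.
Both arguments take place in $B_2$.
\end{remark}

\subsection{Proof of Theorem \ref{T2}}

\textsl{Claim.} Let $q>p$. There are $C_1,K'\ge1$, depending only on the data, with the
following property. If $u$ is a non-negative solution in $\overline B_{K'}\times[-K',K']$
and $u(0,0)\le1$, then $u\le C_1$ in $B_1\times[-1,1]$.

\smallskip
Let $c,C$ be the constants of Theorem~\ref{T1} for $m=c$. Put $\tau:=c\,\theta(2C,4)\ge1$.
Take $K'$ so large that Theorem~\ref{T1} applies with $k=2C$ and $\rho=4$ at every point of
$B_4\times\{-\tau\}$. If $u(y,-\tau)\ge2C$ for some $y\in B_4$, then $u(0,0)\ge2$, contrary
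to the assumption. Hence $u(\cdot,-\tau)<2C$ in $B_4$.

For $1\le r\le3$ put
$$
S(r):=\sup_{B_r\times[-\tau,1]}(u-2C)<\infty .
$$
We may assume that $S(1)>0$. Suppose that $r+\varrho\le3$ and
$\delta\,\theta(S(r),\varrho)\ge\tau+1$. The function $S(r+\varrho)+2C-u$ is a non-negative
solution in $\overline B_{r+\varrho}\times[-\tau,1]$, and it is at least $S(r+\varrho)$ at
$t=-\tau$. Since $\theta$ increases with the level, Lemma~\ref{persist} with $j=0$ covers
the whole interval $[-\tau,1]$ in each ball $B_\varrho(y)$, $y\in B_r$. It bounds this
function below by $c_0S(r+\varrho)$ in $B_r\times[-\tau,1]$. In other words,
\begin{equation}\label{KO}
S(r)\le(1-c_0)\,S(r+\varrho).
\end{equation}

Put $S_i:=(1-c_0)^{-i}S(1)$, and define $\varrho_i$ by
$\delta\,\theta(S_i,\varrho_i)=\tau+1$. Then
$\sum_{i\ge0}\varrho_i=\gamma S(1)^{-(q-p)/p}$. If this sum were at most $2$, induction with
\eqref{KO} would give $S(1+\varrho_0+\dots+\varrho_{i-1})\ge S_i$ for every $i$. This
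contradicts $S(3)<\infty$. So the sum exceeds $2$, and $S(1)\le\gamma$. The Claim is proved.

\smallskip
Now normalize so that $(x_0,t_0)=(0,0)$, $\rho=1$ and $u(0,0)=1$, and let $K:=K'+1$. The
Claim is the upper bound in \eqref{elliptic}. Put $k:=1/(2C_1)$ and
$\varepsilon:=\theta(k,1)<1$. Suppose that $u(x,t)\le k$ for some $x\in B_1$ and
$|t|\le\varepsilon$. The Claim, centred at $(x,t)$ and rescaled to the level $k$, then gives
$u(0,0)\le C_1k=\frac12$. This contradiction proves the lower bound. \qed

\section{Sharpness of the range}\label{S7}

We prove Theorem~\ref{T3}. Put $d:=p/(q-p)$. Then $d(q-1)=d(p-1)+p$, and the assumption of
the theorem is equivalent to
\begin{equation}\label{sub}
0<d\le\frac{n-p}{p-1}.
\end{equation}
We look for a solution of the form $u(x,t)=e^{-dt}U(e^{-t}|x|)$.

Let $X:=\{H\in C[0,\infty):0\le H\le d\}$, with the topology of locally uniform convergence.
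For $H\in X$ define
$$
P(r):=\Big(r^{1-n}\int_0^rs^{n-1}H(s)^{q-1}\,ds\Big)^{\frac1{p-1}},\qquad
U(r):=1-\int_0^rP(s)\,ds,\qquad Z(r):=d\,U(r)-rP(r).
$$
The function $P^{p-1}$ vanishes at $0$ and has Lipschitz constant at most $d^{\,q-1}$. Also
$Z\le d$. Hence $H\mapsto Z_+$ maps $X$ continuously into a relatively compact subset of
$X$. By the Schauder--Tychonoff theorem there is $H\in X$ with $H=Z_+$.

We claim that $Z\ge0$ for this $H$. Otherwise, since $Z(0)=d>0$, there are $0<r_1<r_2$ with
$Z(r_1)=0$ and $Z<0$ on $(r_1,r_2)$. On this interval $H=0$, so $r^{n-1}P^{p-1}$ is constant
and $rP'=-\frac{n-1}{p-1}P$. By \eqref{sub},
$$
Z'=-(d+1)P-rP'=\Big(\frac{n-p}{p-1}-d\Big)P\ge0\quad\text{on }(r_1,r_2),
$$
a contradiction. Thus $H=Z$. Moreover, $(r^dU)'=r^{d-1}Z\ge0$ and $U(0)=1$, so $U>0$
everywhere.

The function $U(|x|)$ is of class $C^1$. Its flux $-P(|x|)^{p-1}x/|x|$ is locally Lipschitz
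and has divergence $-Z(|x|)^{q-1}$. Therefore $u(x,t)=e^{-dt}U(e^{-t}|x|)$ is positive, of
class $C^1$, and satisfies
$$
u_t=-e^{-dt}Z(e^{-t}|x|),\qquad
{\rm div}\big(|\nabla u|^{p-2}\nabla u\big)=-e^{-(d(p-1)+p)t}\,Z(e^{-t}|x|)^{q-1}
=|u_t|^{q-2}u_t .
$$

So $u$ solves \eqref{model} in $\R^n\times\R$, and $u(0,t)=e^{-dt}$. For $R>0$ the function
$u_R(x,t):=u(Rx,\theta(1,R)t)$ is again a positive solution in the whole space, and
$u_R(0,0)=1$. For every fixed $t>0$ we have $u_R(0,t)\to0$ as $R\to\infty$. After a
translation and a rescaling into $\Omega_T$, these solutions violate \eqref{harnack} and the
lower bound in \eqref{elliptic}, whatever the constants. \qed

\end{document}
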